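\documentclass[10pt,a4paper,leqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\kk{\Bbbk}
\def\Gm{\mathbb{G}_m}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\Db{\mathrm{D}^b}
\def\Dsg{\mathrm{D}_{\rm sg}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HHH}{H}
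\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hmax}{ht^+}
\DeclareMathOperator{\hmin}{ht^-}

\title{Linear sections of adjoint varieties and simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the derived category of every smooth hyperplane section of an adjoint variety of type $B$, $D$, $E$, $F$ or $G$. In types $D$ and $E$, its non trivial part is the category of graded matrix factorisations of a deformation of the simple singularity of the same type. The same holds for general sections of codimension two and three. In the other types, linear sections are governed by a sheaf of Clifford type algebras on the dual projective space, which proves a conjecture of Benedetti and Perrin. The proofs are uniform and use the Joseph ideal in large characteristic.
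\end{abstract}

\section{Introduction}

The derived categories of linear sections of a homogeneous space are understood in few cases, essentially those in which a homological projective dual \cite{Ku2} has been found. For adjoint varieties outside the elementary types $A$ and $C$, the model is Kuznetsov's treatment of type $G_2$ \cite{Ku1}.

Let $G$ be a simple, simply connected complex group, not of type $A$ or $C$, with Lie algebra $\fg$. Let $X\subset\PP(\fg^\vee)$ be its \textbf{adjoint variety}. It has dimension $2m-1$ and index $m$, where $m+1$ is the dual Coxeter number. A subspace $L\subset\fg$ of dimension $\ell\leq m$ is called \textbf{transverse} if its zero locus $X_L\subset X$ has codimension $\ell$. Benedetti and Perrin \cite{BP} computed the cohomology and the quantum Chevalley formula of smooth hyperplane sections, and drew from them predictions on derived categories. We address the following.

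\begin{question}
Describe $\Db(X_L)$ in terms of $\fg$ and $L$.
\end{question}

\paragraph{Lefschetz collections.}
We first split off a trivial part. Let $r$ be the rank and $h$ the Coxeter number of $G$.

\begin{theorem}[see Proposition \ref{prop:bundles} and Theorem \ref{thm:res}]\label{intro:X}
There is a sum $A=A_1\oplus\dots\oplus A_s$ of exceptional vector bundles on $X$ and, for every transverse $L$, a semiorthogonal decomposition
$$\Db(X_L)=\langle\Ku(X_L),A,A(1),\dots,A(m-\ell-1)\rangle,$$
where $A(n)$ stands for the exceptional collection $(A_i(n))_i$.
\begin{enumerate}
\item In types $B_n$, $F_4$, $G_2$ we have $s=n,3,2$ and $\Ku(X)=0$.
\item In types $D$ and $E$ we have $s=r$, and $\Ku(X)$ is the derived category of a Dynkin quiver $Q$ of the type of $G$.
\end{enumerate}
\end{theorem}

This shape of $\Db(X)$ was conjectured by Kuznetsov and Smirnov \cite{KS}, in agreement with the structure of the quantum cohomology \cite{PS}. It was established by explicit computations in types $G_2$ \cite{Ku1}, $B_n$ \cite{Ku3}, $D_n$ \cite{KS} and $F_4$ \cite{Smi}. Full exceptional collections, without Lefschetz structure, exist on all flag varieties \cite{SvdK}. We give a proof covering $E_6$, $E_7$ and $E_8$ as well. In all types we need properties of $A$ which come from this proof.

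\paragraph{Simply laced types.}
Let $f$ be the simple singularity of the type of $G$.
\begin{center}
\begin{tabular}{cccc}
Type & $f$ & degrees $(a,b,c)$ of $(x,y,z)$ & $\deg f=h$\\ \hline
$D_n$ & $x^{n-1}+xy^2+z^2$ & $(2,n-2,n-1)$ & $2n-2$\\
$E_6$ & $x^4+y^3+z^2$ & $(3,4,6)$ & $12$\\
$E_7$ & $x^3y+y^3+z^2$ & $(4,6,9)$ & $18$\\
$E_8$ & $x^5+y^3+z^2$ & $(6,10,15)$ & $30$
\end{tabular}
\end{center}
The Jacobian ring of $f$ has a monomial basis $\varphi_1,\dots,\varphi_r$ with $\deg\varphi_i=h-d_i$, where the $d_i$ are the degrees of $G$. Given invariants $c_i\in\CC[\fg]^G$ of degree $d_i$, the polynomial
$$F=f+c_1\varphi_1+\dots+c_r\varphi_r$$
on $\fg\times\CC^3$ has degree $h$. Let $F_L$ be its restriction to $L\times\CC^3$. We write $\MF(F_L)$ for the category of graded matrix factorisations, and $\MF_0(F_L)$ for the subcategory of those supported at the origin. Our main result is the following.

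\begin{theorem}[see Proposition \ref{prop:embed} and Theorem \ref{thm:main}]\label{intro:main}
Let $G$ be of type $D$ or $E$. There are generators $c_1,\dots,c_r$ of $\CC[\fg]^G$ with the following properties.
\begin{enumerate}
\item For every transverse $L$ there is a fully faithful functor $\MF_0(F_L)\to\Ku(X_L)$.
\item If $X_L$ is smooth and the non-zero elements of $L$ are regular, then $F_L$ has an isolated singularity and
$$\Ku(X_L)\simeq\MF(F_L).$$
This applies to all smooth hyperplane sections and to general sections of codimension $2$ and $3$.
\end{enumerate}
\end{theorem}

By Orlov's theorem \cite{Orl} this has a geometric form.

\begin{corollary}
In case 2, the orbifold $\cS_L=\{F_L=0\}\subset\PP(1^\ell,a,b,c)$ is smooth of dimension $\ell+1$, and
$$\Db(\cS_L)=\langle\Ku(X_L),\cO,\dots,\cO(\ell)\rangle.$$
The $h$-th power of the Serre functor of $\Ku(X_L)$ is the shift by $(\ell+1)(h-2)$.
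\end{corollary}

For example, a smooth hyperplane section of $E_8/P_8$ has dimension $56$. Its derived category consists of $224$ exceptional bundles and of the non trivial part of a del Pezzo orbifold of degree $30$ in $\PP(1,6,10,15)$. Irregular elements have codimension $3$ in $\fg$, so for $\ell\geq4$ we only obtain the embedding of part 1.

\paragraph{Non simply laced types.}
Here there is no condition of regularity.

\begin{theorem}[see Subsection \ref{sub:nsl}]\label{intro:nsl}
Let $G$ be of type $B_n$, $F_4$ or $G_2$. There is a locally free sheaf of algebras $\cC$ on $\PP(\fg)$ with the following properties.
\begin{enumerate}
\item If $L$ is transverse and $X_L$ is smooth, then $\Ku(X_L)\simeq\Db(\PP(L),\cC)$.
\item For a smooth hyperplane section $Y$, the category $\Ku(Y)$ is generated by $s$ completely orthogonal exceptional objects.
\item Away from the dual variety of $X$, the algebra $\cC$ is Azumaya over a connected cover of $\PP(\fg)$ of degree $s$. This cover is simply branched along the dual variety.
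\end{enumerate}
\end{theorem}

Part 2 is conjectured in \cite[Subsection 5.3]{BP}, where a triple cover of $\PP^{51}$ is also predicted in type $F_4$. The case of $G_2$ is due to Kuznetsov \cite{Ku1}.

\paragraph{Method.}
The bundle $A$ comes from the Joseph ideal reduced modulo $p$. Producing bundles from quantisations in characteristic $p$ is an idea of Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} and of Kaledin \cite{Kal}. We show that highest weight modules generate $\Ku(X)$ and are periodic there. These modules live on the Schubert divisor, which by a theorem of Knop \cite{Kno} has one singular point, a simple singularity. This identifies $\Ku(X)$. Finally $\Ku(X_L)$ is obtained from $\Ku(X)$ by a curved deformation, which by equivariance is pulled back from $\fg/\!/G$.

\paragraph{Notations.}
We fix a Cartan subalgebra $\fh$ and positive roots. We write $W$ for the Weyl group, $\Theta$ for the highest root, $\Delta_l$ for the set of long roots and $\rho^\vee$ for the half sum of positive coroots. The group $K_0(X)$ has rank $|\Delta_l|$. The ring $Z=\bigoplus_n\HHH^0(X,\cO(n))$ of the minimal nilpotent orbit is factorial and Gorenstein of dimension $2m$, with $\omega_Z=Z(-m)$. Its irrelevant ideal is $\fm$, and a hat denotes completion at $\fm$. Modules are finitely generated, and generation of triangulated categories allows direct summands. We set $\kk=\overline{\mathbb{F}}_p$, where $p$ is large enough for finitely many statements, proved over $\CC$, to survive reduction.

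\section{An order on the cone over $X$}

\subsection{The Joseph ideal modulo $p$}

The Joseph ideal $J\subset U(\fg)$ is the only completely prime primitive ideal attached to the minimal orbit. It is maximal and its infinitesimal character is a rational weight \cite{Jos}. The simple algebra $U_\CC=U(\fg)/J$ satisfies $\gr U_\CC=Z$ \cite{BJ}. By uniqueness $J$ is defined over $\mathbb{Q}$ and stable under the antipode, so left and right modules play the same role. Let $U$ be the reduction of $U_\CC$ to $\kk$ (see also \cite{ATW}). We identify varieties over $\kk$ with their Frobenius twists.

\begin{lemma}\label{lem:U}
The image of the $p$-centre in $U$ is $Z$. The $Z$-algebra $U$ is maximal Cohen--Macaulay and is Azumaya away from $\fm$. As bimodules, $U\simeq\Hom_Z(U,Z)$.
\end{lemma}

\begin{proof}
The image is a $G$-stable domain over which $U$ is finite, so it has dimension $2m$. Its spectrum consists of nilpotent elements, because the infinitesimal character is $\mathbb{F}_p$-rational. It is thus the closure of the minimal orbit. The $Z$-module $U$ is a filtered deformation of $\gr U$, viewed as a module over its $p$-th powers. Hence it is maximal Cohen--Macaulay of rank $p^{2m}$. Its fibre at a point of the orbit has dimension $p^{2m}$, and all modules over this fibre have dimension divisible by $p^m$ \cite{Pre}. So the fibre is a matrix algebra. The reduced trace gives the last isomorphism away from $\fm$, hence everywhere by reflexivity.
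\end{proof}

We use the following result of Bezrukavnikov and Mirkovi\'c, see \cite[\S\S1.5, 1.6, 5.5]{BM} and \cite[Theorem 4.5]{BL}. Let $U_\lambda$ be the quotient of $U(\fg_\kk)$ with infinitesimal character $\lambda$. For $p$ large there is a finite graded $\kk[\fg^\vee]$-algebra $\mathbf{A}=\bigoplus_{n\geq0}\mathbf{A}_n$, with $\fg$ in degree $2$ and $\mathbf{A}_0$ semi-simple, such that $\widehat{\mathbf{A}}$ and $\widehat U_0$ are Morita equivalent over the $p$-centre.

\begin{proposition}\label{prop:Lambda}
There is a graded $Z$-algebra $\Lambda=\bigoplus_{n\geq0}\Lambda_n$, with $\fg$ in degree $2$ and $\Lambda_0=\kk^s$, such that $\widehat\Lambda$ and $\widehat U$ are Morita equivalent over $\widehat Z$.
\end{proposition}

\begin{proof}
The algebra $U$ is a quotient of $U_\lambda$ for an integral $\lambda$ in the closure of the fundamental alcove. By \cite{BMR} we have $\widehat U_\lambda=\End(\mathcal{V}_\lambda)^{\rm op}$, where $\mathcal{V}_\lambda$ is a bundle on the completed Springer resolution representing the functor of global sections of twisted $\mathcal{D}$-modules. By \cite[Lemma 6.1.2]{BMR}, the functor $\RHom(\mathcal{V}_\lambda,-)$ is the composition of the equivalence $\RHom(\mathcal{V}_0,-)$ with an exact translation functor. So $\mathcal{V}_\lambda$ corresponds to a projective $\widehat U_0$-module, and $\widehat U_\lambda$ is Morita equivalent to $\epsilon\widehat{\mathbf{A}}\epsilon$ for an idempotent $\epsilon\in\mathbf{A}_0$. We may take this algebra basic.

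The ideal of $\epsilon\widehat{\mathbf{A}}\epsilon$ corresponding to $\widehat U$ is prime by Lemma \ref{lem:U}. Only finitely many primes lie over the ideal of the minimal orbit, and the divisible group $\kk^*$ fixes each of them. So the ideal is graded, and we let $\Lambda$ be the corresponding quotient of $\epsilon\mathbf{A}\epsilon$.
\end{proof}

\subsection{Exceptional bundles}

\begin{proposition}\label{prop:bundles}
There are a vector bundle $A=A_1\oplus\dots\oplus A_s$ on $X_\kk$ and numbers $\varepsilon_i\in\{0,1\}$ such that
$$\Lambda=\bigoplus_{i,j,n}\Hom(A_i,A_j(n)),$$
with $\Hom(A_i,A_j(n))$ in degree $2n+\varepsilon_j-\varepsilon_i$. We have $\Ext^j(A,A(n))=0$ for $0<j<2m-1$ and all $n$. The bundle $A$ lifts to $\CC$ with the same properties.
\end{proposition}

\begin{proof}
Lemma \ref{lem:U} holds for $\Lambda$. Let $\sigma$ act on $\Lambda_n$ by $(-1)^n$. By the Skolem--Noether theorem, the elements $\gamma$ with $\sigma(v)\gamma=\gamma v$ for all $v$ form a reflexive graded $Z$-module of rank one. It is free since $Z$ is factorial. A generator is a homogeneous unit, so it has degree $0$, and its square is a scalar. We may thus write it as $\sum_i(-1)^{\varepsilon_i}1_i$, where the $1_i$ are the primitive idempotents of $\Lambda_0$.

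Placing $1_j\Lambda_n1_i$ in degree $(n+\varepsilon_i-\varepsilon_j)/2$ then defines an Azumaya algebra on $X$. Since $X$ is rational, this algebra is $\mathcal{E}nd(A)$ for a bundle $A$. The formula and the vanishing express that $\Lambda$ is Cohen--Macaulay. The vanishing allows us to lift the $A_i$ to the Witt ring $W(\kk)$, and shows that the spaces $\Hom(A_i,A_j(n))$ lift flatly. We finally embed $W(\kk)$ in $\CC$.
\end{proof}

\subsection{Reminders on singularity categories}\label{sub:rem}

Here the field is $\kk$ or $\CC$. Graded $\Lambda$-modules split into two blocks according to parity. We keep the block of the modules $\bigoplus_{i,n}\Hom(A_i,\mathcal{F}(n))$, graded by $2n-\varepsilon_i$, and write $(1)$ for the shift by two degrees. Set
$$\theta=(-1)[2].$$

A transverse $L$ is a regular sequence on $\Lambda$. The algebra $\Lambda_L=\Lambda/(L)$ is Gorenstein with dualising bimodule $\Lambda_L(\ell-m)$, and its modules modulo those of finite length are the coherent sheaves on $X_L$. Orlov's theorem \cite{Orl,BS} gives the decomposition of Theorem \ref{intro:X}, with
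$$\Ku(X_L)\simeq\Db(\Lambda_L)/{\rm Perf}(\Lambda_L).$$
We set $\cR=\Ku(X)$ and recall some standard facts, see \cite{Buc,Eis}.

\medskip
\noindent(a) The quotient of $\Ku(X_L)$ by the simple modules is the singularity category $\Dsg(X_L)$. So the simple modules generate the objects which are perfect on $X_L$. If one of $N,N'$ is perfect on $X_L$, then
\begin{equation}\label{eq:serre}
\Hom(N,N')^\vee=\Hom(N',\theta^{m-\ell}N[\ell-1]).
\end{equation}

\noindent(b) Each object is represented by a minimal acyclic complex $T$ of projectives, its complete resolution. We say that a generator of degree $\delta$ in homological position $j$ lies in \textbf{strand} $\delta-j$. The differential does not increase strands, $\theta$ preserves them and $[1]$ lowers them by one.

\medskip
\noindent(c) Each $w\in L^\vee$ defines an Eisenbud operator $w:{\rm id}\to\theta$. If $w\neq0$, $L'=\ker w$ and $i:\Lambda_{L'}\to\Lambda_L$ is the projection, there is a triangle
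\begin{equation}\label{eq:tri}
i^*i_*N\to N\xrightarrow{\ w\ }\theta N.
\end{equation}
An object is called \textbf{torsion} if all these operators are nilpotent on it.

\medskip
Let $S_i$ be the $i$-th simple module, placed in degree $\varepsilon_i$, and set $\Sigma=\bigoplus_iS_i[\varepsilon_i]$. Then $\Hom(N,\theta^n\Sigma[j])$ is dual to the space of generators of strand $-j$ in positions $2n+j$ and $2n+j+1$. The minimal resolution of $\Sigma$ lies in strands $\geq0$, and its strand $0$ is dual to the $\CC[L]$-algebra (or $\kk[L]$-algebra)
$$\Cl_L=\bigoplus_{n\geq0}\Hom_{\Db(\Lambda_L)}(\Sigma,\theta^n\Sigma).$$
This definition makes sense for every $L\subset\fg$ if $\Lambda_L$ is read as a Koszul complex. Since there is no strand $-1$, the triangle \eqref{eq:tri} gives
\begin{equation}\label{eq:cl}
\Cl_{L'}=\Cl_L/w\Cl_L.
\end{equation}

\section{Highest weight modules}

In this section we produce generators of $\cR$ over $\kk$.

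\subsection{A duality}

Grade $U_\CC$ and $U$ by the eigenvalues of ${\rm ad}\,\rho^\vee$, which we call \textbf{heights}. Let $\cM^+$ and $\cM^-$ be the finite sets of simple highest and lowest weight $U_\CC$-modules. On such a module $M$, the eigenvalues of $\rho^\vee$ are rational and have a common fractional part $\nu_M$. We take their integral parts as heights.

\begin{lemma}
For $M\in\cM^\pm$ we have $\Ext^j(M,U_\CC)=0$ for $j\neq m$. The right module $DM=\Ext^m(M,U_\CC)$ is simple, and its heights are bounded on the same side as those of $M$.
\end{lemma}

\begin{proof}
The module $M$ has Gelfand--Kirillov dimension $m$. As $U_\CC$ is simple, no non-zero module has smaller dimension. Since $\gr U_\CC$ is Gorenstein, $\Ext^j(M,U_\CC)$ vanishes for $j<m$ and has dimension at most $2m-j$. So it vanishes for $j>m$, and $D$ is an exact duality. Finally $\gr DM$ is a subquotient of $\Ext^m_Z(\gr M,Z)$, which is finite over $Z/{\rm Ann}(\gr M)$.
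\end{proof}

Let $M^\dagger$ be the graded dual of $DM$. Then $M\mapsto M^\dagger$ is a bijection $\cM^\pm\to\cM^\mp$ preserving $\nu_M$. We use the same letters for the reductions of these modules to $\kk$.

\begin{lemma}\label{lem:range}
Fix an integer $j_0$. For $p$ large the following hold.
\begin{enumerate}
\item For $M,M'\in\cM^+\cup\cM^-$ and $2m<j\leq j_0$, the space $\Ext^j_U(M',M)$ has height $0$. It vanishes if $\nu_M\neq\nu_{M'}$.
\item For $M\in\cM^\mp$ there is a morphism $M^\dagger\to M[m]$ of height $0$. It induces isomorphisms on $\Ext^j_U(M',-)$ for all $M'\in\cM^\pm$ and $2m<j\leq j_0-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The associated graded of this space is a subquotient of $\Ext^j_{\gr U}(\gr M',\gr M)$. For $j>2m$ the latter is supported at the vertex, so its heights are bounded independently of $p$. Since ${\rm ad}\,\rho^\vee$ is inner, a height $n$ can occur only if $n+\nu_M-\nu_{M'}\equiv0$ modulo $p$. For $p$ large this forces $n=0$ and $\nu_M=\nu_{M'}$.

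2. Say $M\in\cM^-$. Central elements of positive height kill $M'$, those of negative height kill $M$, and the copy of $\fh$ in $Z$ kills both. So the supports of $M$ and $M'$ meet only at $\fm$. By Lemma \ref{lem:U} and local duality, ${\rm R}\Gamma_\fm(M)=(DM)^\vee[-m]$, where the graded dual is now taken over $\kk$. Hence
$$\RHom(M',M[m])=\RHom(M',(DM)^\vee),$$
naturally in $M'$. Reducing the pairing between $M^\dagger$ and $DM$ gives a map $\iota:M^\dagger\to(DM)^\vee$, and thus our morphism. For $p$ large, $\iota$ is bijective in any prescribed finite range of heights. Choose a range containing the heights of the generators of the first $j_0+2$ terms of a free resolution of $M'$. Then $\iota$ induces isomorphisms on the height $0$ part of $\Ext^j(M',-)$, and we conclude by 1.
\end{proof}

\subsection{Periodicity}

We now pass to completions of height graded modules. For a simple one $S$, let $\hmax S$ and $\hmin S$ be its largest and smallest heights. Since $S$ is restricted, we have
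\begin{equation}\label{eq:spread}
\hmax S-\hmin S\leq\beta p,
\end{equation}
where $\beta$ is the sum of the heights of the positive roots. The highest weights of $U$ are the points of a finite scheme defined over a localisation of $\ZZ$. So for $p$ large we have $|\cM^+|=s$, and $S$ is the only simple quotient of a height shift $\Delta(S)$ of a module in $\cM^+$. The other composition factors of $\Delta(S)$ have smaller $\hmax$. The symmetric statements hold for $\cM^-$ and $\hmin$, and for right modules.

For a projective $P\neq0$, let $\mu(P)$ be the minimum of $\hmax$ over its simple quotients.

\begin{lemma}\label{lem:drop}
Let $T$ be a minimal complex of projectives with $T_j\neq0$. If $\Hom(T,\Delta(S))$ is exact in position $j$ for all $S$, then $T_{j+1}\neq0$ and $\mu(T_{j+1})<\mu(T_j)$.
\end{lemma}

\begin{proof}
Choose a quotient $S$ of $T_j$ with $\hmax S=\mu(T_j)$, and lift it to a map $T_j\to\Delta(S)$. By minimality this map is not a coboundary, so it is not a cocycle. Thus $T_{j+1}$ maps non trivially to the radical of $\Delta(S)$.
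\end{proof}

\begin{proposition}\label{prop:period}
For $p$ large, the cone of $M^\dagger\to M[m]$ is perfect over $\widehat U$.
\end{proposition}

\begin{proof}
Say $M\in\cM^-$. Let $T$ be the minimal resolution of the image of this cone under the duality $\RHom(-,\widehat U)$. By Lemma \ref{lem:range}, the complex $\Hom(T,DM')$ is exact in positions $m<j<j_0-2m$, in all heights and for all $M'\in\cM^+$. If $T$ is infinite, then $\mu(T_j)$ decreases strictly in this range by Lemma \ref{lem:drop}.

Now $T$ is a summand of a cone built on free resolutions of $DM$ and $DM^\dagger$. In our range these are reductions of fixed resolutions, so they are generated in heights in $[-p,p]$. By \eqref{eq:spread} we get $\mu(T_j)\in[-p,(\beta+1)p]$. Moreover $\mu(T_j)$ takes at most $s$ values modulo $p$, as its class is determined by $\nu_M$ and a highest weight. So it takes at most $(\beta+3)s$ values. This bound is independent of $j_0$ and $p$, and we get a contradiction by taking $j_0=(\beta+3)s+4m+2$.
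\end{proof}

The operator $\rho^\vee-{\rm height}$ commutes with $U$. Its generalised eigenvalues split our modules into $p$ blocks. We shift the heights of each $M\in\cM^\pm$, by an integer depending only on $\nu_M$, so that $M$ lies in block $0$. Morphisms between modules of this block have height divisible by $p$, and we call the quotient by $p$ their \textbf{weight}. A basic projective generator of the block endows $\widehat\Lambda$ with weights. A root vector in $Z$ has as weight the height of its root. We write $\sh1$ for the shift of weights, so that maps $N\to N'$ of weight $1$ are maps $N\to N'\sh1$ of weight $0$.

\begin{lemma}
The grading of $\Lambda$ can be chosen to commute with weights. Each $M\in\cM^\pm$ then comes from a bigraded $\Lambda$-module.
\end{lemma}

\begin{proof}
Degrees and weights are two actions of $\Gm$ on $\widehat\Lambda$ which commute on $\widehat Z$. Consider the pro-algebraic group of automorphisms of $\widehat\Lambda$ lying over this action of $\Gm^2$ on $\widehat Z$. Its maximal tori are conjugate under $\widehat Z$-linear automorphisms, which gives the first claim.

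Let $M\in\cM^+$ and write $M=P/K$ with $P$ its projective cover. Choose $B$, independent of $p$, such that $M$ has a presentation with relations at most $B$ below its top height $n$. For $p$ large, $M$ agrees with its simple quotient in heights $\geq n-B$. Hence $K$ is the smallest submodule of ${\rm rad}\,P$ such that all composition factors of ${\rm rad}\,P/K$ have $\hmax<n-B$. This description is invariant under the grading action.
\end{proof}

Place the generator of $M$ in degree $0$, and let $-\kappa(M)$ be the degree of the generator of $\Ext^m_\Lambda(M,\Lambda)$. The socle of $\HHH^m_\fm(M)$ is the image of $\iota$ and has degree $\kappa(M)-2m$. If we place the generator of $M^\dagger$ in this degree, Proposition \ref{prop:period} gives an isomorphism $M^\dagger\simeq M[m]$ of weight $0$ in $\cR$. Let $2t\leq2s$ be the length of the orbit of $M$ under $\dagger$. Going around this orbit we obtain, in weight $0$,
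\begin{equation}\label{eq:period}
M(q)\simeq M[2mt],\quad\text{that is}\quad\theta^qM\simeq M[2q-2mt],\qquad\text{where}\quad 2q=\sum_{M'\text{ in the orbit}}(2m-\kappa(M')).
\end{equation}

\subsection{Generators of the residual category}

\begin{proposition}\label{prop:gen}
We have the following results.
\begin{enumerate}
\item For $M,M'\in\cM^+$, all the spaces $\Hom_\cR(M,M'(n)[j])$ have weight $0$.
\item The twists of the modules in $\cM^+$ generate $\cR$.
\item If $M\neq0$ in $\cR$, then $q>mt$ in \eqref{eq:period}.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Since $M'[2m]$ is a twist of $M'^{\dagger\dagger}$, we may assume $2m<j\leq4m$. The space is then an $\Ext$ group, and Lemma \ref{lem:range} applies.

2. We work with bigraded modules. Let $\cR_n$ be generated by the twists of the $M\sh n$ for $M\in\cM^+$. By 1 these categories are completely orthogonal. Let $S$ be simple. By \eqref{eq:period}, only finitely many values of $\hmax$ occur among the generators of the complete resolution of $M$. So $S$ is orthogonal to $\cR_n$ for $n$ outside a finite set $I$. For the same reason, there is $n_0$ such that $\bigoplus_{n\in I}\cR_n$ is orthogonal to every module whose composition factors all have $\hmax\leq n_0$. Call such modules low. By \eqref{eq:serre}, these orthogonalities hold in both directions.

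The kernel of $\Delta(S)\to S$ has a finite filtration whose quotients are a low module and simple modules of smaller $\hmax$. By induction, $S$ lies in the category generated by the $\cR_n$ and the low modules. Hence $S=S'\oplus S''$, with $S'\in\bigoplus_{n\in I}\cR_n$ and $S''$ orthogonal to all the $\cR_n$.

Assume $S''\neq0$, and let $T$ be its complete resolution. By Lemma \ref{lem:drop}, $\hmax$ tends to $+\infty$ on the simple quotients of $T_j$ as $j\to-\infty$. The modules of $\cM^-$ lie in $\cR_0$, so by symmetry $\hmin$ tends to $-\infty$. This contradicts \eqref{eq:spread}. We conclude since the simple modules generate $\cR$.

3. The lowest degree in a complete resolution increases strictly with the position, so $q\geq mt$. Let $\cR'$ be generated by the twists of those $M$ for which $q=mt$. A power of $\theta$ fixes these generators and shifts the other ones non trivially. As $\cR$ is proper, the two kinds are orthogonal. So $\cR'$ is a direct factor of $\cR$, and it is smooth and proper.

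If $q=mt$, then $\kappa\leq m$ for some member $M$ of the orbit. In large positions, the complete resolution of $M$ agrees with its minimal resolution, which has strands $\geq0$. In position $j\ll0$, it is dual to the term of position $m-1-j$ in the resolution of $\Ext^m(M,\Lambda)$, so it has strands $\leq\kappa-m+1\leq1$. Since $\theta^qM\simeq M$, only the strands $0$ and $1$ occur.

Thus $\cR'$ has a generator $E$ with $\theta E\simeq E$ and with strands in $\{0,1\}$. For degree reasons $\Hom(E,E[j])=0$ for $j<-1$. By \eqref{eq:serre} the same holds for $j>0$. So $\cR'$ is the category of finite dimensional modules over a connective dg algebra, and $\theta$ preserves its standard t-structure. For $N$ in the heart we get $\Hom(N,N)^\vee=\Hom(N,\theta^mN[-1])=0$. Hence $\cR'=0$.
\end{proof}

\begin{corollary}\label{cor:slope}
Let $N,N'\in\cR$. For $j$ fixed, $\Hom(N,\theta^nN'[j])=0$ when $|n|\gg0$. For $j\ll0$, this space vanishes for all $n\leq0$.
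\end{corollary}

\begin{proof}
We may take $N'\in\cM^+$. A positive power of $\theta$ is then a positive shift on $N'$, and $\cR$ is proper.
\end{proof}

In particular each strand of the resolution of $\Sigma$ over $\Lambda$ is finite.

\section{The Schubert divisor}

In this section we compute $\cR$. We work over $\kk$ until Theorem \ref{thm:res}.

\subsection{Knop's singularity}\label{sub:knop}

Let $e$ be the sum of the simple root vectors. It is a section of $\cO(1)$ of weight $1$, and we let $Y=X_e$ be its zero locus. The operator $w$ has weight $-1$. The singular points of $Y$ are the points of $X$ commuting with $e$. They form a closed $\Gm$-stable set whose only fixed point is the highest root line, so this line is the only singular point.

On the affine cell centred at this point, $Y$ has equation $e/e_{-\Theta}$, of weight $h$. So the equivariant category $\Dsg^{\Gm}(Y)$ is a category of graded matrix factorisations, in which
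\begin{equation}\label{eq:shifts}
[2]\simeq\sh h\qquad\text{and}\qquad(1)\simeq\sh{h-1}.
\end{equation}
The category $\Dsg(Y)$ is $2$-periodic and Calabi--Yau of odd dimension. It is generated by any of its non-zero objects \cite{Tak}.

In types $D$ and $E$, Knop \cite{Kno} proved that the singularity of $Y$ is simple, of the type of $G$. By the graded splitting lemma, Kn\"orrer periodicity and \cite{KST}, we get
\begin{equation}\label{eq:kst}
\Dsg^{\Gm}(Y)\simeq\MF(f)\simeq\Db(Q).
\end{equation}
Here the grading shift is the inverse $\tau^{-1}$ of the Auslander--Reiten translation.

\subsection{Linear factorisations}

A \textbf{linear factorisation} is a complex of projective $\Lambda_e$-modules, contained in strand $0$, which comes from a matrix factorisation of $e$ over $\Lambda$. Equivalently, it is a complex in strand $0$ on which $w$ is invertible. Maps between such complexes are matrices over $\Lambda_0$, so they form an abelian category.

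\begin{lemma}\label{lem:lin}
Let $P,P'$ be linear factorisations. Then $\Hom(P,P'[j])$ vanishes for $j<0$, and equals $\Hom_{\Dsg(Y)}(P,P'[j])$ for $j>0$.
\end{lemma}

\begin{proof}
These spaces are the cohomology of the complex $E$ of maps of matrix factorisations. As a $Z$-module, $E$ is a finite sum of modules $1_i\Lambda1_{i'}$, with $\Lambda_j$ in cohomological degree $j$. This gives the vanishing. The only local cohomology of $\Lambda$ is $\HHH^{2m}_\fm(\Lambda)$, which lives in degrees $\leq-2m$. So ${\rm R}\Gamma_\fm(E)$ has no cohomology in positive degree. Finally, the sections of $E$ on the punctured cone compute morphisms in $\Dsg(Y)$.
\end{proof}

\begin{lemma}\label{lem:split}
Assume that $\Cl_e$ is infinite dimensional.
\begin{enumerate}
\item In $\Ku(Y)$ we have $\Sigma=P\oplus\Sigma'$, with $P\neq0$ a linear factorisation and $\Sigma'$ torsion.
\item Some linear factorisation is not perfect on $Y$.
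\end{enumerate}
\end{lemma}

\begin{proof}
1. By \eqref{eq:tri} and Corollary \ref{cor:slope}, $w$ is bijective on $\Cl_e$ in large degrees. So in large positions, the strand $0$ of the resolution of $\Sigma$ agrees with a linear factorisation $P\neq0$. This gives a map $P\to\Sigma$.

Let $P'$ be a linear factorisation. We have $\Hom(P',\Sigma[j])=0$ for $j\neq0$, and $\Hom(P',\Sigma)$ is an exact functor of $P'$. For degree reasons, a chain map from $P'$ to the resolution of $\Sigma$ lands in strand $0$, and there are no homotopies. Hence $\Hom(P',\Sigma)=\Hom(P',P)$, and $P$ is injective among linear factorisations. A class in $\Hom(P,P[1])$ defines an extension of linear factorisations, so it vanishes. By Lemma \ref{lem:lin} and the Calabi--Yau property, $P$ is zero in $\Dsg(Y)$. By the same lemma, $\Hom(P,P[j])=0$ for $j\neq0$.

The cone $\Sigma'$ of $P\to\Sigma$ therefore satisfies $\RHom(P,\Sigma')=0$. Since $\theta P\simeq P$, formula \eqref{eq:serre} gives $\RHom(\Sigma',P)=0$. So $\Sigma=P\oplus\Sigma'$. In large positions $\Sigma'$ has no generator of strand $0$. Thus $\Hom(\Sigma',\theta^n\Sigma)=0$ for $n\gg0$, and $\Sigma'$ is torsion.

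2. Let $P_0$ be an indecomposable summand of $P$, with its weights. With weights, the Serre functor in \eqref{eq:serre} is $\theta^{m-1}\sh1$, and $w$ gives $\theta P_0\simeq P_0\sh1$. So $P_0$ has a non-zero endomorphism of weight $m$, and it is not simple. We get a non split extension of linear factorisations. By Lemma \ref{lem:lin}, its ends are non-zero in $\Dsg(Y)$.
\end{proof}

\subsection{The residual category}

\begin{proposition}\label{prop:knop}
Assume $\cR\neq0$. Then $\Cl_e$ is finite dimensional, and there is a fully faithful functor $\cR\to\Dsg^{\Gm}(Y)$ commuting with $(1)$.
\end{proposition}

\begin{proof}
The modules in $\cM^+$ are killed by $e\in Z$, so they define objects of $\Ku(Y)$. For two of them, let $H_i$ be the part of weight $i$ in $\bigoplus_{n,j}\Hom_{\Ku(Y)}(M,\theta^nM'[j])$. By \eqref{eq:tri} and Proposition \ref{prop:gen}.1, the map $w:H_{i+1}\to H_i$ is bijective for $i\neq0$, and we have a long exact sequence
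\begin{equation}\label{eq:les}
\cdots\to H_1\xrightarrow{\ w\ }H_0\to\bigoplus_{n,j}\Hom_\cR(M,\theta^nM'[j])\to H_1\to\cdots
\end{equation}

Suppose that $\Cl_e$ is infinite dimensional. By Lemma \ref{lem:split} and Subsection \ref{sub:knop}, $\Ku(Y)$ is generated by torsion objects and by objects on which $w$ is invertible. These two classes are completely orthogonal, so every object is a sum of one of each. Take $M=M'$ non-zero in $\cR$. For $n$ large we get $w^n{\rm id}_M\in w^{n+1}H_1$. As $w^n$ is injective on $H_0$, we deduce ${\rm id}_M\in wH_1$. Then \eqref{eq:les} gives $M=0$ in $\cR$, a contradiction.

So $\Cl_e$ is finite dimensional and $\Sigma$ is torsion. The cones of $w$ are restrictions from $X$. Hence the torsion objects are exactly those which are perfect on $Y$, and $\Dsg(Y)$ is obtained from $\Ku(Y)$ by inverting $w$.

We claim that $H_1=0$. For $N\in\Ku(Y)$ set
$$\Phi(N)=\varprojlim_n\Hom(M,\theta^{-n}N).$$
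By \eqref{eq:tri} and Corollary \ref{cor:slope} this tower stabilises, so $\Phi$ is cohomological. It vanishes on torsion objects. It thus factors through $\Dsg(Y)$, and $\Phi(N[2])\simeq\Phi(N)$. For $j\ll0$, the same corollary gives $\Phi(N[j])=\Hom(M,N[j])$, which vanishes because $\Ku(Y)\subset\Db(Y)$. So $\Phi=0$. Every element of $H_1$ is infinitely divisible by $w$ in a compatible way, and the claim follows.

Let $\cK$ be generated by the twists of the modules of $\cM^+$ in the weighted version of $\Ku(Y)$. Its morphisms are given by $H_0$. By \eqref{eq:les} and Proposition \ref{prop:gen}.2, the functor $i_*:\cK\to\cR$ is an equivalence. Since $w^n:H_0\to H_{-n}$ is bijective, the functor $\cK\to\Dsg^{\Gm}(Y)$ is fully faithful.
\end{proof}

\begin{theorem}\label{thm:res}
The following hold over $\kk$ and over $\CC$.
\begin{enumerate}
\item In types $B_n$, $F_4$, $G_2$ we have $\cR=0$ and $s=n,3,2$.
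\item In types $D$ and $E$ we have $\cR\simeq\Db(Q)$ and $s=r$. The algebra $\Cl_\xi$ is finite dimensional for every regular $\xi\in\fg$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work over $\kk$. Note that $sm+{\rm rk}\,K_0(\cR)=|\Delta_l|$.

1. The pair $(m,h)$ is $(2n-2,2n)$, $(8,12)$ or $(3,6)$, and $|\Delta_l|/m$ is $n$, $3$ or $2$. Suppose that $M\in\cM^+$ is non-zero in $\cR$. Comparing \eqref{eq:period} and \eqref{eq:shifts} in the proper category $\Dsg^{\Gm}(Y)$, we get $q(h-1)=mth$. As $h-1$ is prime to $mh$, it divides $t$. But $t\leq s\leq|\Delta_l|/m<h-1$, a contradiction.

2. Here $m=h-1>r$ does not divide $|\Delta_l|=rh$, so $\cR\neq0$. By \eqref{eq:shifts}, the image of $\cR$ in \eqref{eq:kst} is stable under $\tau$. A non-zero thick subcategory of $\Db(Q)$ which is stable under $\tau$ is the whole category.

Exceptional collections lift to $W(\kk)$, and their complexes of morphisms commute with reduction. Fullness lifts, since a perfect complex with zero reduction vanishes. A strong collection with algebra $\kk Q$ lifts to one with algebra $W(\kk)Q$. This gives $\cR$ over $\CC$. By semicontinuity $\Cl_e$ is finite dimensional over $\CC$ as well.

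Strand $0$ of a minimal resolution stops as soon as one of its terms vanishes. So the $\xi\neq0$ with $\Cl_\xi$ finite dimensional form an open cone, which is $G$-stable since $A$ is rigid. This cone contains $e$, hence every regular element \cite{Kos}.
\end{proof}

\section{Derived categories of linear sections}

From now on we work over $\CC$.

\subsection{Non simply laced types}\label{sub:nsl}

\begin{proof}[Proof of Theorem \ref{intro:nsl}]
Since $\cR=0$, a simple $\Lambda$-module has a finite minimal resolution. By the Gorenstein property, this resolution has length $2m$, its last term is generated $2m$ degrees above the first, and its dual resolves a simple module. It therefore lies in a single strand. So $\Hom(\Sigma,\theta^n\Sigma[j])=0$ for $j\neq0$ in $\Db(\Lambda)$.

By \eqref{eq:tri}, Nakayama's lemma and induction on $\ell$, the same holds in $\Db(\Lambda_L)$ for all $L$. We also get that $\Cl_L$ is finite and free over $\CC[L]$, and that it is the restriction of $\Cl_\fg$. Let $\cC$ be the sheaf of algebras on $\PP(\fg)$ defined by $\Cl_\fg$.

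1. We have just seen that $\Lambda_L$ is Koszul. By Koszul duality \cite[\S2.12]{BGS}, the functor
$$N\mapsto\bigoplus_n\RHom(N,\theta^n\Sigma)$$
is a fully faithful contravariant functor from $\Db(\Lambda_L)$ to complexes of graded $\Cl_L$-modules. Its values have finitely generated cohomology, by \eqref{eq:tri} and because $N$ is perfect over $\Lambda$. It sends $\Sigma$ to $\Cl_L$ and the indecomposable projectives onto the simple modules, up to shifts. Passing to quotients and dualising over $\cO_{\PP(L)}$, we get an embedding $\Ku(X_L)\subset\Db(\PP(L),\cC)$. Its image is generated by the twists of $\cC^\vee$, and has zero left orthogonal. It is admissible since $X_L$ is smooth, so it is everything.

2. By 1 we have $\Ku(Y)=\Db(\cC_\xi)$ for a finite dimensional algebra $\cC_\xi$. The Serre functor $\theta^{m-1}$ is t-exact, so $\cC_\xi$ is semi-simple. The varieties $X$ and $Y$ have the same Euler characteristic \cite{BP}. Hence $\cC_\xi$ has $sm-s(m-1)=s$ simple modules.

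3. Over the locus of smooth sections, $\cC$ is separable and its centre is \'etale of degree $s$. The monodromy representation on $\HHH^*(Y)$ is the sum of the associated permutation representation and a trivial one. The vanishing cohomology has rank $s-1$ and no invariants \cite{BP,BBP}, so the cover is connected. Picard--Lefschetz reflections act on it as transpositions.
\end{proof}

\subsection{Curved deformations}

We set up the form of Koszul duality needed in the simply laced case. Let $B$ be an $A_\infty$-algebra with a second grading, so that elements have a bidegree whose first entry is the cohomological degree. Give the coordinates $y_1,\dots,y_\ell$ on $L$ bidegree $(0,1)$. A \textbf{deformation} of $B$ over $L$ is a homogeneous curved $A_\infty$-structure $\mathbf{m}$ on $B[[y]]$ which reduces to that of $B$. An \textbf{equivalence} is a possibly curved $A_\infty$-morphism which is a quasi-isomorphism modulo $y$.

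Let $K=\CC[y]\otimes\bigwedge(\eta_1,\dots,\eta_\ell)$ be the Koszul algebra, with $d\eta_i=y_i$. The dg algebra $\End_{\CC[y]}K$ is generated by the $\eta_i$ and the derivations $\partial_i=\partial/\partial\eta_i$. Give $y_i$ and $\eta_i$ order $1$ and $\partial_i$ order $-1$. The augmentation ideal of $K$ is acyclic. So $(B[[y]],\mathbf{m})\otimes_{\CC[y]}K$ has a Maurer--Cartan element of positive order, unique up to gauge. Twisting $(B[[y]],\mathbf{m})\otimes_{\CC[y]}\End K$ by this element gives an $A_\infty$-algebra without curvature, which we denote by $B(\mathbf{m})$.

An equivalence transports Maurer--Cartan elements, and induces a quasi-isomorphism on the associated graded for the order. Thus $B(\mathbf{m})$ depends, up to quasi-isomorphism, only on the equivalence class of $\mathbf{m}$. If $B$ is a dg algebra and $\mathbf{m}$ only adds a curvature $\sum y_ig_i$, with the $g_i$ closed and central, then the Maurer--Cartan element is $\pm\sum g_i\eta_i$. We use this in two cases.

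\medskip
\noindent(i) Let $T$ be the complete resolution of a generator of $\cR$, and set $B=\bigoplus_n\Hom^\bullet(T,\theta^nT)$. The elements of $\fg\subset Z$ are central in $B$, of bidegree $(2,-1)$. Let $\mathbf{m}_L$ have curvature $\sum y_i\xi_i$, where $(\xi_i)$ is the basis of $L$ dual to $(y_i)$. The inclusion $B\otimes\bigwedge(\partial_i)\subset B(\mathbf{m}_L)$ is a quasi-isomorphism, and $d\partial_i=\pm\xi_i$. For $L$ transverse and $i:\Lambda\to\Lambda_L$, we get
$$B(\mathbf{m}_L)\simeq\bigoplus_n\RHom_{\Ku(X_L)}(i^*T,\theta^ni^*T).$$

\noindent(ii) Let $T'$ be a generator of $\MF(f)$, and set $B'=\bigoplus_n\Hom^\bullet(T',T'(n))$. This is an algebra over $\CC[x,y,z][u^{\pm1}]$, with $u$ of bidegree $(2,-h)$. Given invariants $c=(c_i)$, let $\mathbf{m}'_L(c)$ have curvature $u(F_L-f)$. Write $F_L-f=\sum y_ig_i$. Then $B'(\mathbf{m}'_L(c))$ is the bigraded endomorphism algebra of the tensor product of $T'$ with the Koszul factorisation of $\sum y_ig_i$. The completion plays no role, since all variables have positive degree. The twists of this object generate $\MF_0(F_L)$.

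\subsection{Simply laced types}

Let $G$ be of type $D$ or $E$. We take for $T$ and $T'$ the objects corresponding to the path algebra of $Q$.

\begin{lemma}\label{lem:B}
We have the following results.
\begin{enumerate}
\item The bigraded dg algebras $B$ and $B'$ are quasi-isomorphic.
\item The group $G$ acts on $B$, and trivially on its cohomology.
\item The space $\HH^2(B')$ is spanned by the classes of the central elements $u\varphi_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. It is enough to show that $\theta\simeq\tau^{-1}$ as dg autoequivalences of $\Db(Q)$. The group of these is the product of $\langle\tau\rangle$ with the automorphism group of the Dynkin diagram \cite{MY}. The Serre functor is $\tau[1]$, so \eqref{eq:serre} gives $\theta^{h-1}=\tau[2]=\tau^{1-h}$. We conclude since $h-1$ is prime to the order of the group of the diagram.

2. Exceptional objects are $G$-equivariant, so $G$ acts on $\Lambda$, $T$ and $B$. We may replace $B$ by its $G$-finite part. Morphisms between indecomposable objects of $\Db(Q)$ are spanned by compositions of irreducible ones. The latter span one-dimensional $\Hom$ spaces, on which $G$ acts trivially.

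3. Over $\CC[u^{\pm1}]$, the Hochschild cohomology of $B'$ is the Jacobian ring of $f$ tensored with $\CC[u^{\pm1}]$ \cite{Dyc}. In particular it is even. The result follows from the exact sequence
$$\HH^2(B'/\CC[u^{\pm1}])\to\HH^2(B'/\CC)\to\HH^{\rm odd}(B'/\CC[u^{\pm1}]).\qedhere$$
\end{proof}

\begin{proposition}\label{prop:embed}
There are invariants $c_i\in\CC[\fg]^G$ of degree $d_i$ such that, for every transverse $L$, the subcategory of $\Ku(X_L)$ generated by $i^*\cR$ is equivalent to $\MF_0(F_L)$.
\end{proposition}

\begin{proof}
Let $H$ be the common minimal model of $B$ and $B'$. Transfer $\mathbf{m}_\fg$ to $H$ by homological perturbation, using a $G$-equivariant contraction. Since $G$ acts trivially on $H$, the resulting deformation has coefficients in $\CC[[\fg]]^G$. Transfer also the deformations $\mathbf{m}'_\fg(c)$ to $H$.

Suppose that, for some $c$ and after a gauge transformation with invariant coefficients, the two deformations agree in orders $<n$ along $\fg$. Their difference in order $n$ is a Hochschild cocycle of bidegree $(2,-n)$, with coefficients in the invariants of degree $n$. By Lemma \ref{lem:B}, its class is a combination of those $u\varphi_i$ for which $d_i=n$. We absorb this combination into the corresponding $c_i$, and remove the remaining coboundary by a gauge transformation of order $n$. By induction we find $c$ such that $\mathbf{m}_\fg$ and $\mathbf{m}'_\fg(c)$ are equivalent. Restricting to $L$ gives $B(\mathbf{m}_L)\simeq B'(\mathbf{m}'_L(c))$. By (i) and (ii), the two categories are the categories of perfect graded modules over these algebras.
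\end{proof}

\begin{theorem}\label{thm:main}
Let the $c_i$ be as in Proposition \ref{prop:embed}.
\begin{enumerate}
\item Let $L$ be transverse, with $X_L$ smooth and all non-zero elements of $L$ regular. Then $F_L$ has an isolated singularity and $\Ku(X_L)\simeq\MF(F_L)$.
\item The invariants $c_i$ generate $\CC[\fg]^G$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By \eqref{eq:cl} and Theorem \ref{thm:res}, $\Cl_L$ is a finite $\CC[L]$-module whose restriction to every line through the origin has finite length. So it is finite dimensional, and the same holds for all $L'\subset L$. Thus $\Sigma$ is torsion over each $\Lambda_{L'}$. Applying \eqref{eq:tri} along a flag of $L$, we see that $\Sigma$ lies in the category generated by $i^*\cR$. Since $X_L$ is smooth, the twists of $\Sigma$ generate $\Ku(X_L)$. Hence $\Ku(X_L)\simeq\MF_0(F_L)$.

It follows that $\MF_0(F_L)$ is smooth and proper, hence admissible in $\MF(F_L)$. Its orthogonal is zero, since the twists of the residue field detect all non-zero objects. So every matrix factorisation is supported at the origin, and the singularity is isolated.

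2. By the theorem of Brieskorn and Slodowy \cite{Slo}, the base of the semiuniversal deformation of $f$ is $\fh/W$, and its discriminant $\delta$ is the product of the roots. So $c$ is a graded endomorphism of $\fh/W$. The section $X_\xi$ is smooth exactly when $\xi$ is regular semi-simple \cite{BMa}. For such $\xi$, part 1 shows that the surface $f+\sum c_i(\xi)\varphi_i=0$ is smooth. So $\delta\circ c$ vanishes only where $\delta$ does. As $\delta$ is irreducible and the degrees agree, $\delta\circ c$ is a non-zero multiple of $\delta$.

The multiplicity of $\delta$ at the class of $\xi\in\fh$ is the rank of the system of roots vanishing at $\xi$. It equals $r$ only at the origin. But $\delta\circ c$ has multiplicity at least $r$ along $c^{-1}(0)$, so $c^{-1}(0)=\{0\}$. Hence $c$ is finite of degree $\prod d_i/\prod d_i=1$.
\end{proof}

The irregular elements form a cone of codimension $3$ \cite{Kos}, so a general $L$ with $\ell\leq3$ satisfies the assumptions of part 1. This completes the proof of Theorem \ref{intro:main}.

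\begin{remark}
An automorphism of $\fh/W$ preserving $\delta$ lifts to $\fh$. As $c$ is graded, it is induced by a scalar multiple of an automorphism of the root system. So for $L=\CC\xi$, the surface $\cS_L$ is the natural compactification of the fibre of the subregular Slodowy slice over the class of $\xi$.
\end{remark}

\end{document}
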